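# A solution of the Douglas problem for operator-valued functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all norm closed algebras between $H^\infty(B(\mathcal H))$ and $L^\infty(B(\mathcal H))$, where $\mathcal H$ is a separable Hilbert space. Each is generated by $H^\infty(B(\mathcal H))$ and adjoints of interpolating inner functions. For $\mathcal H=\mathbb C$ this is the Chang–Marshall theorem. In infinite dimensions we classify these algebras by ideals of sequences in the disc and show that, unlike in the scalar case, every proper one lies in a maximal one. The proof combines analytic truncation, stopping times and the solution of the Kadison–Singer problem.

## 1. Introduction

Let $\alpha$ be a flow on an operator algebra $X$, and let $A=X^\alpha([0,\infty))$ be its subalgebra of analytic elements. The maximality problem asks when no closed algebra lies strictly between $A$ and $X$. Behind it is the larger problem of finding all the algebras in between. The prototype is Wermer's theorem [25] that the disc algebra is maximal in $C(\mathbf T)$. It was carried over to commutative flows by Forelli [7] and Muhly [14], to W\*-dynamical systems by Solel [22], and to C\*-dynamical systems by Peligrad and Zsidó [18] and Kishimoto [10]. Peligrad [17] unified these results by means of a strong Connes spectrum. In all of them the algebras are closed in a topology for which the flow is continuous.

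The situation is much richer when $X$ is a von Neumann algebra and all *norm* closed algebras are admitted. For the rotation flow on $L^\infty(\mathbf T)$, Hoffman and Singer [9] showed that a closed algebra properly containing $H^\infty$ contains $C(\mathbf T)$, which gives $w^*$-maximality. They also showed that $H^\infty$ lies in no maximal norm closed subalgebra. Douglas asked whether every closed algebra between $H^\infty$ and $L^\infty$ is generated by $H^\infty$ and conjugates of inner functions (see [21]). Chang [5] and Marshall [13] proved this, with interpolating Blaschke products.

Their theorem extends to matrices of a fixed size by taking entries. In infinite dimensions there is no such reduction, and the usual function theory breaks down: the corona theorem [24] and the Carleson embedding theorem [15] both fail. The closest operator-valued results known to us are the approximation theorems of Douglas–Rudin type in [2] and [11]. They do not keep the adjoints of the approximating inner functions inside a prescribed subalgebra, which is the essential difficulty in Douglas's problem.

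In this paper we solve the problem for the rotation flow on $X=L^\infty(\mathbf T)\,\bar\otimes\,B(\mathcal H)$. Our main result (Theorem 4.5) says that every norm closed algebra between $A=H^\infty(B(\mathcal H))$ and $X$ is generated by $A$ and adjoints of interpolating inner functions. When $\dim\mathcal H=\infty$, it also identifies the lattice of these algebras with the lattice of ideals of sequences in the disc, for an explicit scalar preorder (Definition 4.2). It follows that $X$ is then generated over $A$ by the adjoint of a single inner function, and that $A$ lies in maximal norm closed subalgebras (Corollary 4.6). The scalar Chang–Marshall theorem is not used, so we obtain a new proof of it. Coefficient algebras of types II and III, and other flows, are not treated.

The idea is to attach to $b\in X$ a sequence of points of the disc with two properties. It is large enough for reproducing kernels at these points to dominate the Hankel operator of $b$ up to a small error. It is small enough for the corresponding diagonal matrix of Blaschke factors to be invertible over the algebra generated by $A$ and $b$. We first solve a convex relaxation, in which the points have fractional multiplicities. The theorem of Marcus, Spielman and Srivastava [12] then makes the multiplicities integral, with no dependence on the dimension.

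Section 2 collects the tools. Section 3 constructs the sequences for matrix-valued functions. Section 4 passes to infinite dimensions and proves the main result.

## 2. Notations and preliminary results

All Hilbert spaces are separable. We write $\mathbf D$ for the unit disc, $m$ for normalized Lebesgue measure on $\mathbf T$, and $\zeta$ for the variable on $\mathbf T$. The Schatten norm of an operator $x$ is $|x|_p$. A vector $v$ is regarded as an operator defined on $\mathbb C$, and its length is $|v|$. For a function $x$ we put $\|x\|_p=(\int|x|_p^p\,dm)^{1/p}$, and $\|x\|_\infty$ is the essential supremum of the operator norm. Products and adjoints of functions are taken pointwise on $\mathbf T$. The rank one operator $\langle\cdot,f\rangle f$ is denoted by $[f]$.

Let $L^\infty(E,F)$ be the space of bounded weakly measurable $B(E,F)$-valued functions, and $H^\infty(E,F)$ its analytic part. Let $P_+$ be the Riesz projection and $P_-=1-P_+$. For $x\in L^\infty(E,F)$ and $f\in H^2(E)$, put
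$$T_xf=P_+(xf),\qquad H_xf=P_-(xf).$$
These operators act on matrix functions column by column. From now on $X=L^\infty(\mathcal H,\mathcal H)$ and $A=H^\infty(\mathcal H,\mathcal H)$.

For $z\in\mathbf D$ put
$$d_z=1-|z|^2,\qquad k_z=\frac{d_z^{1/2}}{1-\bar z\zeta},\qquad \beta_z=\frac{\zeta-z}{1-\bar z\zeta},\qquad dm_z=|k_z|^2dm .$$
We have $|k_z|^2\le4/d_z$ and $|\langle k_z,k_w\rangle|^2=1-|\beta_z(w)|^2$. For analytic $f$ and $u$, we have $\langle f,k_zv\rangle=d_z^{1/2}\langle f(z),v\rangle$ and $T_u^*(k_zv)=k_zu(z)^*v$.

For $s>0$ put
$$\kappa_z=d_z^{1/2}k_z=1+\bar z\beta_z,\qquad \varphi_{z,s}=\frac{\kappa_z}{\kappa_z+s}.$$
Since $\operatorname{Re}\kappa_z>0$ and $\beta_z$ carries $m_z$ to $m$,
$$|\kappa_z+s|\ge\max(s,|\kappa_z|),\qquad \lim_{s\to0}\ \sup_z\|1-\varphi_{z,s}\|_{L^4(m_z)}=0. \tag{1}$$

**2.1. Definition.** *An intermediate algebra is a norm closed algebra $B$ with $A\subset B\subset X$. We denote by $B(E,F)$ the closed linear span of $H^\infty(E,F)$ and $H^\infty(\mathcal H,F)\,B\,H^\infty(E,\mathcal H)$.*

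*A function $\theta\in H^\infty(E,E)$ is inner if it is unitary almost everywhere. It is interpolating if, in addition, $K_\theta=H^2(E)\ominus\theta H^2(E)$ has a Riesz basis of the form $(k_{z_j}v_j)$.*

*For a sequence $S=(z_j)$ in $\mathbf D$, possibly finite or empty and possibly with repetitions, let $\Theta_S=\operatorname{diag}(\beta_{z_j})$. It acts on the space $\ell^2(S)$ with orthonormal basis $(e_j)$. Put*
$$Z(B)=\{S:\ \Theta_S^*\in B(\ell^2(S),\ell^2(S))\}.$$

Clearly $B(F,G)B(E,F)\subset B(E,G)$ and $B(\mathcal H,\mathcal H)=B$. For inner $\theta$, the projection onto $K_\theta$ is $H_{\theta^*}^*H_{\theta^*}$. The vectors $k_{z_j}e_j$ form an orthonormal basis of $K_{\Theta_S}$.

We use the following known results.

**2.2. Theorem.** *i) [26] Let $w\ge1$ be an integrable matrix function. There is an analytic contraction $g$, the inverse of an outer factor of $w$, such that $g^*wg=1$, $g(0)\ge(\int w\,dm)^{-1/2}$, and $-2\operatorname{Tr}\log g(0)=\int\operatorname{Tr}\log w\,dm$.*

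*ii) [20, Section 8] $P_+$ is bounded for $\|\cdot\|_4$, with a bound independent of the coefficient spaces.*

*iii) (Commutant lifting [23].) Let $V_1,V_2$ be coisometries. A bounded operator $\Gamma$, defined on a closed invariant subspace of $V_1$ and satisfying $\Gamma V_1=V_2\Gamma$, extends to the whole space with the same norm and the same relation.*

*iv) [12, Theorem 1.4] Let $y_1,\dots,y_r$ be independent, finitely valued random vectors with $\sum\mathbb E[y_i]\le1$ and $\mathbb E\|y_i\|^2\le t$. Then $\sum[y_i]\le(1+\sqrt t)^2$ with positive probability.*

*v) If $\sum[w_j]$ is bounded and $\inf\|w_j\|>0$, then $(w_j)$ is a finite union of Riesz sequences.*

Part iv) is stated in [12] with $\sum\mathbb E[y_i]=1$, and one reduces to that case by adding short deterministic vectors. Part v) is the paving theorem [12, Theorem 6.1] applied to the Gram matrix.

The case $q=0$ of the second part of the next lemma is known; compare [3].

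**2.3. Lemma.** *i) Let $S=(z_j)$ and $v_j\in E$. If $\sum[k_{z_j}v_j]$ is bounded, it equals $H_y^*H_y$, where $y=\Theta_S^*u$ for some $u\in H^\infty(E,\ell^2(S))$.*

*ii) Let $x\in L^\infty(E,F)$, $y\in L^\infty(E,G)$ and $q\ge0$. If $H_x^*H_x\le q^2+H_y^*H_y$, then $\operatorname{dist}(x-cy,H^\infty(E,F))\le q$ for some $c\in H^\infty(G,F)$.*

**Proof.** i) The map $\Gamma:k_{z_j}e_j\mapsto k_{z_j}v_j$ is bounded on $K_{\Theta_S}$ and intertwines the backward shifts. By Theorem 2.2 iii) it is the restriction of some $T_u^*$ with $u$ analytic. Then $H_y=H_{\Theta_S^*}T_u$, so $H_y^*H_y=\Gamma\Gamma^*$.

ii) The map $(qf,H_yf)\mapsto H_xf$ is a contraction on a subspace of $L^2(E)\oplus H^2(G)^\perp$. It intertwines the coisometries $\zeta\oplus P_-\zeta$ and $P_-\zeta$, so it extends to the whole space. The adjoint of the extension commutes with multiplication by $\bar\zeta$. Hence the extension has the form $(f_1,f_2)\mapsto P_-(wf_1+cf_2)$, with $\|w\|_\infty\le1$ and $c$ bounded and analytic. Thus $H_x=H_{qw+cy}$. ∎

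The last step of the next proof is Cohen's device for proving Wermer's theorem [6].

**2.4. Lemma.** *Let $B$ be an intermediate algebra. If $y\in B(\ell^2(S),F)$ and $\inf_j\|H_y(k_{z_j}e_j)\|>0$, then $S\in Z(B)$.*

**Proof.** By Theorem 2.2 v) we may split $S$ into finitely many parts and assume that $(H_y(k_{z_j}e_j))$ is a Riesz sequence. Then $H_y$ is bounded below, say by $\delta$, on $K_{\Theta_S}$. Let $P$ be the projection onto this space and $M=\|H_y\|$. We have
$$\delta^2\|Pf\|^2\le2\|H_yf\|^2+2M^2(\|f\|^2-\|Pf\|^2).$$
Hence $P\le q^2+CH_y^*H_y$, where $q^2=2M^2/(\delta^2+2M^2)<1$. Lemma 2.3 ii) gives $x\in B(\ell^2(S),\ell^2(S))$ with $\|1-\Theta_Sx\|_\infty<1$. Therefore $\Theta_S^*=x(\Theta_Sx)^{-1}$ belongs to the same algebra. ∎

The following consequence of [12] comes from the work in [16], [8] and [4]. We include a proof.

**2.5. Lemma.** *For every $\varepsilon\in(0,1)$ there is $\eta>0$ with the following property. If $(w_j)$ is a countable family with $\|w_j\|\le1$, $\mu_j\ge0$ and $\sum\mu_j[w_j]\le1$, then there are integers $n_j\ge0$ such that*
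$$\Big\|\sum\eta n_j[w_j]-\sum\mu_j[w_j]\Big\|\le\varepsilon .$$

**Proof.** Suppose first that $Q=\sum[y_j]\le1$ is a finite sum with $\|y_j\|^2\le t\le1$, and work in the span of the $y_j$. Apply Theorem 2.2 iv) to random vectors equal to $\sqrt2y_j\oplus0$ or $0\oplus\sqrt2y_j$ with equal probability, together with short deterministic vectors contributing $(1-Q)\oplus(1-Q)$. We get a partition $Q=Q_1+Q_2$ with $2Q_i+1-Q\le(1+\sqrt{2t})^2$ for $i=1,2$. Hence $\|2Q_1-Q\|\le5\sqrt t$.

Now let $(w_j)$ be finite. Rounding down and repeating vectors, we may assume, with an arbitrarily small error, that all weights equal $2^{-q}$ with $q$ large. As long as the weighted sum is at most $2$, the preceding paragraph lets us delete some vectors and double the other weights, with error at most $10\cdot2^{-q/2}$. Iterate until the weights equal $\eta=2^{-p}$, where $10\sum_{q>p}2^{-q/2}<\varepsilon$.

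For an infinite family put $\tau_n=\varepsilon2^{-n}$. Choose consecutive finite blocks $J_n$ of indices such that
$$\sum_{j\in J_n}\mu_j\|P_{n-2}w_j\|^2\le\tau_n^4,$$
where $P_n$ projects onto the span of the first $n$ blocks and $P_0=P_{-1}=0$. This is possible because $\sum_j\mu_j\|Pw_j\|^2<\infty$ for $P$ of finite rank. For $j\in J_n$ put $c_j=\|P_{n-2}w_j\|/\tau_n$. The indices with $c_j>1$ have total weight at most $\tau_n^2$, and we give them $n_j=0$. Apply the finite case to the remaining vectors $(w_j\oplus c_j)/\sqrt2$ of the block.

Then $D_n=\sum_{J_n}(\eta n_j-\mu_j)[w_j]$ has norm at most $3\varepsilon$, and $\sum_{J_n}\eta n_jc_j^2\le3$. The latter gives $\|D_nP_{n-2}\|\le C\tau_n$. So $D_n$ is within $C\tau_n$ of its compression to $P_n-P_{n-2}$. All partial sums of $\sum D_n$ therefore have norm at most $C\varepsilon$, with $C$ absolute. Rescaling $\varepsilon$ finishes the proof. ∎

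Truncation by outer functions is a familiar method in the interpolation of Hardy spaces; compare [19]. We need a weighted form.

**2.6. Lemma.** *Let $L>0$.*

*i) Let $a$ be an analytic $B(\mathbb C^N,E)$-valued function with $a=x+y$, $\|x\|_\infty\le L$ and $\|y\|_2<\infty$. There is an analytic contraction $g$ such that $\|ag\|_\infty\le2L$ and $\|(a-ag)e\|_2\le3\|ye\|_2$ for all $e\in\mathbb C^N$.*

*ii) Let $(a_j)$ be a finite row of analytic $B(\mathbb C^N,E)$-valued functions with $\|a_j\|_4<\infty$, and let $\rho_j\ge0$. There is an analytic row $(\tilde a_j)$ of norm at most $2L$ with*
$$\sum_j\rho_j\|a_j-\tilde a_j\|_2^2\le9L^{-2}\sum_{j,l}\min(\rho_j,\rho_l)\|a_l^*a_j\|_2^2 .$$

*iii) Let $S=(z_j)$, and let $a_j\in H^4(E)$ satisfy*
$$\Big\|\sum\rho_j^{1/2}a_ja_j^*\Big\|_2^2\le K\sum\rho_jd_{z_j} \tag{2}$$
*for all finitely supported $\rho\ge0$. For each $\gamma>0$ there is a row $\tilde a\in H^\infty(\ell^2(S),E)$ with $\|\tilde a\|_\infty\le12\sqrt K/\gamma$ and $\|(a_j-\tilde a_j)k_{z_j}\|_2\le\gamma$ for every $j$.*

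**Proof.** i) Apply Theorem 2.2 i) to $w=1+L^{-2}y^*y$. Then $\|yg\|_\infty\le L$. Since $(1+t)^{-1/2}\ge1-t/2$,
$$\|(1-g)e\|_2^2+L^{-2}\|yge\|_2^2=2\langle(1-g(0))e,e\rangle\le L^{-2}\|ye\|_2^2. \tag{3}$$
Now use $a-ag=x(1-g)+y-yg$.

ii) Order the indices so that $\rho_1\ge\rho_2\ge\cdots$. Put
$$W_j=1+L^{-2}\sum_{l\le j}a_la_l^*,\qquad x_j=W_j^{-1}a_j,\qquad y_j=a_j-x_j .$$
The inequality $Q^{-1}(Q-P)Q^{-1}\le P^{-1}-Q^{-1}$, valid for positive invertible $P,Q$, gives $x_jx_j^*\le L^2(W_{j-1}^{-1}-W_j^{-1})$. So the row $(x_j)$ has norm at most $L$. Also $(1-W_j^{-1})^2\le W_j-1$, whence $\|y_j\|_2^2\le L^{-2}\sum_{l\le j}\|a_l^*a_j\|_2^2$. Apply i) to the whole row.

iii) The left side of (2) is $\sum_{j,l}(\rho_j\rho_l)^{1/2}\|a_l^*a_j\|_2^2$. Suppose that $S$ is finite. By ii), each convex combination of the numbers $\|a_j-\tilde a_j\|_2^2/d_{z_j}$ can be made at most $9KL^{-2}$ by some analytic row $\tilde a$ of norm at most $2L$. These rows form a weakly compact convex subset of $H^2$. The minimax theorem therefore gives one row for which all these numbers are at most $9KL^{-2}$. Take $L=6\sqrt K/\gamma$. The infinite case follows by $w^*$-compactness. ∎

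## 3. Hankel operators associated with matrix-valued functions

Throughout this section $b\in L^\infty(\mathbb C^n,\mathbb C^n)$ and $\|b\|_\infty\le1$. The positive constants $c,C$ may change from line to line. They never depend on the functions involved or on the sizes of the matrices.

**3.1. Lemma.** *Let $\xi\in H^\infty(\mathbb C^N,\mathbb C^n)$. There are $r_p\in H^\infty(\mathbb C^N,\mathbb C^N)$, $p\in\mathbb Z$, with $\|r_p\|_\infty\le2$, such that the functions $U_p=2^{-p}\xi r_p$ satisfy*
$$\|U_p\|_\infty\le2,\qquad\sum_p4^p\|U_p\|_{4/3}^{4/3}\le C\|\xi\|_2^2,$$
*and, for every $\gamma>0$,*
$$\|H_b\xi\|_2^2\le\gamma\|\xi\|_2^2+C_\gamma\sum_p4^p\|H_bU_p\|_2^2 .$$

**Proof.** Let $g_p$ correspond to $w_p=1+16^{-p}(\xi^*\xi)^2$ as in Theorem 2.2 i). Put
$$r_p=g_p-g_{p-1},\qquad\omega_p=\int\operatorname{Tr}\log w_{p-1}\,dm .$$
The scalar inequality $\sum_p4^p\log(1+16^{1-p}s^4)\le Cs^2$ gives $\sum4^p\omega_p\le C\|\xi\|_2^2$. Since $g_pg_p^*=w_p^{-1}$, we have $\|\xi g_p\|_\infty\le2^p$, and so $\|U_p\|_\infty\le2$. Moreover
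$$\|1-g_p\|_2^2\le2\operatorname{Tr}(1-g_p(0))\le-2\operatorname{Tr}\log g_p(0)=\omega_{p+1}.$$
Consequently $\|r_p\|_2\le2\omega_p^{1/2}$, and $\xi=\sum2^pU_p$ in $L^2$.

Let $e$ be the spectral projection of $\xi\xi^*$ for $(4^p,\infty)$. Both $\int\operatorname{Tr}e\,dm$ and $\|2^{-p}(1-e)\xi\|_4^4$ are at most $\omega_p$. By Hölder's inequality,
$$\|U_p\|_{4/3}\le2\|e\|_{4/3}+\|2^{-p}(1-e)\xi\|_4\|r_p\|_2\le4\omega_p^{3/4}.$$
This proves the second assertion and gives $\|U_p\|_4^4\le C\omega_p$. By Theorem 2.2 ii), for $p\le q$,
$$2^{p+q}|\langle H_bU_p,H_bU_q\rangle|\le C2^{p+q}\|U_p\|_4\|U_q\|_{4/3}\le C2^{(p-q)/2}(4^p\omega_p)^{1/4}(4^q\omega_q)^{3/4}.$$
In the expansion of $\|H_b\xi\|_2^2$, the terms with $|p-q|>D$ therefore contribute at most $C2^{-D/2}\|\xi\|_2^2$. The others contribute at most $(2D+1)\sum4^p\|H_bU_p\|_2^2$. Take $D$ large. ∎

For analytic $V$ we write $V^z=(V-V(z))/\beta_z$.

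**3.2. Lemma.** *Let $V\in H^\infty(\mathbb C,\mathbb C^n)$, $V(0)=0$ and $t>0$. Run Brownian motion from $0$ until it meets $\{|V|=t\}$ or $\mathbf T$, and let $\nu$ be the restriction to $\mathbf D$ of the law of the stopping point. Then*
$$\int|k_z|^2d\nu(z)\le1\ \text{ a.e. on }\mathbf T,\qquad\nu(\mathbf D)\le t^{-4/3}\|V\|_{4/3}^{4/3},$$
$$\|H_b(\bar\zeta V)\|_2^2\le2t^{2/3}\|V\|_{4/3}^{4/3}+2\int\|H_b(V^zk_z)\|_2^2\,d\nu(z).$$

**Proof.** Let $Y$ be the stopping point, and put $m_z=\delta_z$ for $z\in\mathbf T$. The strong Markov property gives $m=\mathbb E\,m_Y$, and hence the first inequality. Also $|V(Y)|\le t$, with equality when $Y\in\mathbf D$, and $\mathbb E|V(Y)|^{4/3}\le\|V\|_{4/3}^{4/3}$. This gives the second inequality, as well as $\mathbb E|V(Y)|^2\le t^{2/3}\|V\|_{4/3}^{4/3}$.

The norm $\|H_b(\bar\zeta V)\|_2$ is the supremum of $|\int h^TbV\,dm|$ over unit vectors $h\in H^2(\mathbb C^n)$, where $T$ denotes transposition. Since $\beta_z\bar k_z=\zeta k_z$ on $\mathbf T$,
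$$\int h^TbV\,dm=\mathbb E\int h^Tb\,V(Y)\,dm_Y+\iint(\zeta k_zh)^Tb\,V^zk_z\,dm\,d\nu(z).$$
The first term is at most $(\mathbb E|V(Y)|^2)^{1/2}$ in modulus. The inner integral in the second is at most $\|k_zh\|_2\|H_b(V^zk_z)\|_2$ in modulus, and $\int\|k_zh\|_2^2\,d\nu\le1$. Apply the Cauchy–Schwarz inequality. ∎

We now introduce the convex relaxation.

**3.3. Definition.** *A $\delta$-packing for $b$ is a finite family of points $z_j\in\mathbf D$, unit vectors $v_j\in\mathbb C^n$, functions $a_j\in H^4(\mathbb C^n)$ and weights $\mu_j\ge0$ such that*
$$\|a_j\|_2^2\le d_{z_j},\qquad\|a_j\|_4^4\le d_{z_j},\qquad\|H_b(a_jk_{z_j})\|_2\ge\delta,$$
$$\sum\mu_ja_ja_j^*\le1\ \text{ a.e.},\qquad R:=\sum\mu_j[k_{z_j}v_j]\le1 .$$

The operators $R$ arising from $\delta$-packings form a convex set containing $0$.

**3.4. Proposition.** *For every $\varepsilon\in(0,1)$ there is $\delta>0$, depending only on $\varepsilon$, with the following property. If $\xi\in H^\infty(\mathbb C^N,\mathbb C^n)$, $\|\xi\|_2=1$ and $\|H_b\xi\|_2^2\ge\varepsilon$, then some $\delta$-packing for $b$ satisfies*
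$$\sum\mu_jd_{z_j}|v_j^*\xi(z_j)|_2^2\ge\delta .$$

**Proof.** In this proof constants may depend on $\varepsilon$.

**Step 1. The points.** Take $U_p$ from Lemma 3.1, and note that $\sum4^p\|U_p\|_2^2\le C$. Regard $U_p$ as a single column with values in the Hilbert space of $n\times N$ matrices, on which $b$ acts by left multiplication. A second application of Lemma 3.1 gives *scalar* functions $r_{pq}$. Put
$$V_{pq}=\zeta U_pr_{pq},\qquad\omega_{pq}=\int|2^{-q}V_{pq}|_2^{4/3}dm .$$
Choosing $\gamma$ small in each application, we get
$$\|V_{pq}\|_\infty\le4,\qquad|V_{pq}|_2\le2^{q+1}\ \text{ pointwise},$$
$$\sum_{p,q}4^{p+q}\omega_{pq}\le C,\qquad\sum_{p,q}4^p\|H_b(\bar\zeta V_{pq})\|_2^2\ge c .$$

Apply Lemma 3.2 to $V_{pq}$, again regarded as a column, with $t=\tau2^q$. Call the resulting measure $\nu_{pq}$. The first term in the last inequality of that lemma is $2\tau^{2/3}4^q\omega_{pq}$. For a small fixed $\tau$ we therefore have
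$$\sum_{p,q}4^p\int\|H_b(V_{pq}^zk_z)\|_2^2\,d\nu_{pq}\ge c,\qquad\sum_{p,q}4^{p+q}\nu_{pq}(\mathbf D)\le C .$$
Give the triples $(p,q,z)$ the measure which equals $4^{p+q}\nu_{pq}$ for fixed $p,q$. Since $\|H_b(V_{pq}^zk_z)\|_2\le2^{q+2}$, there is a set of measure at least $c$ on which
$$\|H_b(V_{pq}^zk_z)\|_2\ge c2^q. \tag{4}$$

Let $F_p$ be the supremum of $|U_p|_{4/3}^{4/3}$ along the Brownian path in $\mathbf D$. Doob's inequality in $L^{4/3}$ gives $\mathbb EF_p\le C\|U_p\|_{4/3}^{4/3}$. Thus the triples with $|U_p(z)|_{4/3}^{4/3}>M4^q$ have measure at most
$$\sum_{p,q}4^{p+q}\,\mathbb P(F_p>M4^q)\le\frac CM\sum_p4^p\,\mathbb EF_p\le\frac CM .$$
Fix $M$ large and remove these triples. For the remaining ones, writing $V=V_{pq}$,
$$\tau^24^q=|V(z)|_2^2\le|V(z)|_{4/3}|V(z)|_4\le2(M4^q)^{3/4}|V(z)|_4 .$$
Hence
$$|V(z)^*V(z)|_2\ge c2^q. \tag{5}$$

Keep only finitely many pairs $(p,q)$ and points in a compact disc, retaining measure at least $c$. For each pair, divide the retained set into finitely many pieces of small hyperbolic diameter. Replace each piece by one of its points, carrying half its $\nu_{pq}$-measure. We obtain finitely many triples $(p_i,q_i,z_i)$ satisfying (4) and (5), with masses $\nu_i>0$. By Harnack's inequality,
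$$\sigma_{pq}:=\sum_{p_i=p,\ q_i=q}\nu_i|k_{z_i}|^2\le1,\qquad c\le\sum_i4^{p_i+q_i}\nu_i\le C. \tag{6}$$

**Step 2. A bounded row and a bounded column.** For fixed $i$ we write $p,q,z,V$ for $p_i,q_i,z_i,V_{p_iq_i}$. Put
$$\lambda_i=4^q\nu_i/d_z,\qquad a_i^0=(\nu_i/d_z)^{1/2}\varphi_{z,s}V^z,\qquad u_i^0=\nu_i^{1/2}k_zV(z)^* .$$
By (1), (4) and (5), we can fix $s>0$ so that $a=a_i^0$ and $u=u_i^0$ satisfy
$$\begin{gathered}\|H_b(ak_z)\|_2^2\ge c\lambda_i,\qquad|u(z)V(z)|_2^2\ge c\lambda_i,\\ \|a\|_2^2+\|u\|_2^2\le C\lambda_id_z,\qquad|a|_2^2\le C\lambda_i\ \text{ a.e.}\end{gathered} \tag{7}$$

Both $a_i^0$ and $(u_i^0)^T$ have the form $x_i=\nu_i^{1/2}k_zG_i$, with $\|G_i\|_\infty\le C$ and $|G_i|_2\le C2^q$. For such a family put
$$W_{pq}=\sum_{p_i=p,\ q_i=q}x_ix_i^*,\qquad W_p=\sum_qW_{pq}.$$
By (6), $W_{pq}\le C\sigma_{pq}$ and $\operatorname{Tr}W_{pq}\le C4^q$. So
$$\|W_p\|_2^2\le C\sum_{q\le q'}4^q\int\sigma_{pq'}\,dm\le C\sum_{p_i=p}4^{q_i}\nu_i .$$
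With $\rho_i=4^{p_i}$ it follows that
$$\sum_{i,l}\min(\rho_i,\rho_l)\|x_l^*x_i\|_2^2\le\sum_{p,p'}2^{-|p-p'|}\,2^p\|W_p\|_2\,2^{p'}\|W_{p'}\|_2\le C .$$
Apply Lemma 2.6 ii) to both families. It gives analytic $a_i,u_i$ with
$$\sum a_ia_i^*\le4L^2,\qquad\sum u_i^*u_i\le4L^2, \tag{8}$$
$$\sum4^{p_i}\big(\|a_i-a_i^0\|_2^2+\|u_i-u_i^0\|_2^2\big)\le CL^{-2}. \tag{9}$$
Next apply Lemma 2.6 i) to each $a_i$, regarded as one column, with $x=a_i^0$. This multiplies $a_i$ by a scalar contraction and achieves $|a_i|_2^2\le C\lambda_i$ almost everywhere. It preserves (8), and it preserves (9) with a larger constant. No constant so far depends on $L$.

Discard the indices for which the parenthesis in (9) exceeds $\lambda_id_z/L$. They contribute at most $C/L$ to $\sum4^{p_i+q_i}\nu_i$. For the other indices, both $\|(a_i-a_i^0)k_z\|_2$ and $|u_i(z)-u_i^0(z)|_2$ are at most $2(\lambda_i/L)^{1/2}$. Fix $L$ large. Then (6) still holds, and (7) holds for $a_i,u_i$, with new constants.

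Since $2^pV=\xi\cdot\zeta r_pr_{pq}$ and $\|r_pr_{pq}\|_\infty\le4$, we obtain
$$\sum d_{z_i}|u_i(z_i)\xi(z_i)|_2^2\ge c\sum4^{p_i}\lambda_id_{z_i}\ge c. \tag{10}$$

**Step 3. Passage to vectors.** Let $e$ be uniformly distributed in $\{-1,1\}^N$, and put $f_{ie}=\lambda_i^{-1/2}a_ie$. For Hilbert space vectors one has $\mathbb E\|\sum\pm y_l\|^4\le3(\sum\|y_l\|^2)^2$. Therefore (7) gives $\mathbb E\|f_{ie}\|_2^2\le Cd_z$ and $\mathbb E\|f_{ie}\|_4^4\le Cd_z$. By the Paley–Zygmund inequality, $\|H_b(f_{ie}k_z)\|_2\ge c$ with probability at least $1/12$. Markov's inequality now gives a set $\mathcal E_i$ of probability at least $1/24$ on which
$$\|f_{ie}\|_2^2\le Cd_z,\qquad\|f_{ie}\|_4^4\le Cd_z,\qquad\|H_b(f_{ie}k_z)\|_2\ge c .$$
The average of $\lambda_if_{ie}f_{ie}^*$ over $\mathcal E_i$ is at most $24a_ia_i^*$.

Diagonalize $u_i(z)^*u_i(z)=\sum_ls_{il}v_{il}v_{il}^*$ with unit vectors $v_{il}$. By (7), $\sum_ls_{il}\le C\lambda_i$. For every $i,l$ and $e\in\mathcal E_i$, take the point $z_i$, the vector $v_{il}$, the function $c_0f_{ie}$ and the weight $c_0s_{il}/\#\mathcal E_i$.

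The pointwise sum in Definition 3.3 is at most $Cc_0^3\sum a_ia_i^*$. The operator $R$ satisfies
$$\langle Rf,f\rangle=c_0\sum d_{z_i}|u_i(z_i)f(z_i)|^2\le c_0\sum\|u_if\|_2^2 .$$
Fix $c_0$ small. By (8) and (10), this is the required packing for some $\delta=\delta(\varepsilon)$. ∎

**3.5. Definition.** *An $(\varepsilon,C)$-system for $x\in L^\infty(E,E)$ consists of a sequence $S=(z_j)$, vectors $v_j\in E$ and a row $a=(a_j)\in H^\infty(\ell^2(S),E)$ such that*

*a) $\sum[k_{z_j}v_j]\le C$ and $H_x^*H_x\le\varepsilon+\sum[k_{z_j}v_j]$;*

*b) $\|a\|_\infty\le C$ and $\|H_x(a_jk_{z_j})\|_2\ge1$ for all $j$.*

**3.6. Theorem.** *For every $\varepsilon>0$ there is $C$, independent of $n$, such that every $n\times n$ matrix trigonometric polynomial $b$ with $\|b\|_\infty\le1$ has a finite $(\varepsilon,C)$-system.*

**Proof.** Assume $\varepsilon<1$ and take $\delta\le1$ from Proposition 3.4. The operator $Q=H_b^*H_b$ has finite rank. For every positive $\Omega$ of trace one,
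$$\sup_R\operatorname{Tr}\Omega(R-\delta Q)\ge-\delta\varepsilon, \tag{11}$$
where $R$ runs over the operators of $\delta$-packings. Indeed, by density we may assume $\Omega=\sum[\xi_l]$, where the $\xi_l$ are the columns of a polynomial $\xi$. If $\operatorname{Tr}\Omega Q<\varepsilon$, take $R=0$. Otherwise use Proposition 3.4.

It follows that $R-\delta Q\ge-2\delta\varepsilon$ for some packing. If not, separate the convex set $\{R-\delta Q\}$ from the open convex set of compact self-adjoint operators with spectrum in $(-2\delta\varepsilon,\infty)$. The separating functional is given by a nonzero positive trace class operator, and its normalization violates (11).

For this packing consider the matrix functions $y_j=d_{z_j}^{-1/2}a_ja_j^*$ as vectors in $L^2$. They have norm at most $1$. For a matrix function $Y$,
$$|\langle Y,y_j\rangle|=d_{z_j}^{-1/2}\Big|\int\langle Ya_j,a_j\rangle\,dm\Big|\le\|Ya_j\|_2 ,$$
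and so $\sum\mu_j[y_j]\le1$.

Apply Lemma 2.5, with error $\delta\varepsilon/2$, to $(k_{z_j}v_j\oplus y_j)/\sqrt2$. After repeating each index $n_j$ times, we have
$$\delta(Q-3\varepsilon)\le\eta\sum[k_{z_j}v_j]\le2,\qquad\eta\sum[y_j]\le2,$$
where $\eta$ depends only on $\varepsilon$. Since $\sum\rho_j^{1/2}a_ja_j^*=\sum(\rho_jd_{z_j})^{1/2}y_j$, the second inequality gives (2) with $K=2/\eta$. Lemma 2.6 iii) yields a row $\tilde a$, bounded in terms of $\varepsilon$, with $\|H_b(\tilde a_jk_{z_j})\|_2\ge\delta/2$ for all $j$.

The vectors $(\eta/\delta)^{1/2}v_j$ and the row $2\tilde a/\delta$ form a $(3\varepsilon,C)$-system. ∎

## 4. Norm closed algebras containing the subalgebra of analytic elements

We first extend Theorem 3.6 to all of $X$. Matrix polynomials are not norm dense, so we cut a symbol into almost orthogonal blocks, as in the method of quasicentral approximate units [1].

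**4.1. Proposition.** *For every $\varepsilon>0$ there is $C$, independent of $\mathcal H$, such that every $b\in X$ with $\|b\|_\infty\le1$ has an $(\varepsilon,C)$-system.*

**Proof.** Assume $\varepsilon<1$ and let $C$ be the constant of Theorem 3.6. Fix $\eta=\min(\varepsilon,1/(8C))$ and put $\eta_n=2^{-n}\eta$.

Compress the Fejér means of $b$ to increasing finite dimensional subspaces of $\mathcal H$. This gives matrix trigonometric polynomials $c_n$ of norm at most $1$ which converge $*$-strongly to $b$ on $L^2(\mathcal H)$. Let $P_n\uparrow1$ be finite rank projections on $H^2(\mathcal H)^\perp$. The compact operators $H_{c_n}-P_nH_b$ tend weakly to zero. Passing to convex combinations of tails, we may therefore assume
$$\|H_{c_n}f\|\le\|H_bf\|+\eta\|f\|\qquad\text{for all }n,f. \tag{12}$$

We shall pass to a subsequence and put $b_n=c_n-c_{n-1}$, with $c_0=0$. Let $g_n$ correspond to $1+\eta_n^{-2}b_n^*b_n$ as in Theorem 2.2 i), extended by the identity to $\mathcal H$. Then $\|b_ng_n\|_\infty\le\eta_n$. The subsequence can be chosen so that
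$$\|H_{b_l}T_{1-g_n}\|\le\eta_n,\qquad\|H_{b_l}^*H_{b_n}\|\le\eta_n/n\qquad(l\le n-2). \tag{13}$$
Indeed, fix $c_1,\dots,c_{n-2}$ and let the indices of $c_{n-1}$ and $c_n$ tend to infinity. Then $b_n\to0$ $*$-strongly. By (3), the contractions $g_n$ tend strongly to $1$, and hence so do their adjoints. As the $H_{b_l}$ are compact, both norms in (13) tend to zero.

Put $h_n=(1+g_n)/2$. For $n\le N$ of the same parity as $N$, define
$$G_n=h_N\cdots h_{n+4}h_{n+2}(1-g_n),\qquad G_n'=(1-g_n)h_{n+2}h_{n+4}\cdots h_N .$$
We have $(1-g_n)(1-g_n)^*\le4(1-h_nh_n^*)$, and likewise with adjoints on the left. By telescoping, $\sum G_nG_n^*\le4$ and $\sum G_n'^*G_n'\le4$. By (13) and $\|b_ng_n\|_\infty\le\eta_n$,
$$\|H_{b_n}T_{G_n}-H_{b_n}\|\le2\eta_n,\qquad\|H_{b_n}T_{G_n'}-H_{b_n}\|\le2\eta_n. \tag{14}$$
Take $w^*$-limits as $N\to\infty$ in each parity. We obtain $G_n,G_n'\in A$ for all $n$, satisfying (14), $\sum G_nG_n^*\le8$ and $\sum G_n'^*G_n'\le8$.

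Choose an $(\varepsilon,C)$-system $(z_j,v_j,a_j)_{j\in J_n}$ for $b_n/2$, and put $R_n=\sum_{J_n}[k_{z_j}v_j]$. For $j\in J_n$ let
$$\hat v_j=G_n'(z_j)^*v_j,\qquad\hat a_j=G_na_j .$$
The row of all the $\hat a_j$ has norm at most $3C$, and
$$R:=\sum_j[k_{z_j}\hat v_j]=\sum_nT_{G_n'}^*R_nT_{G_n'}\le8C .$$
For $j\in J_n$ and $f=\hat a_jk_{z_j}$, (14) and (12) give
$$2-2\eta_nC\le\|H_{b_n}f\|\le2\|H_bf\|+6\eta C .$$
Hence $\|H_bf\|\ge1/2$.

Finally, for any unit vector $f$, (13) and (14) give
$$\begin{aligned}\|H_bf\|^2&\le2\eta+3\sum_n\|H_{b_n}f\|^2\\&\le2\eta+24\sum_n\big(\eta_n^2+\varepsilon\|G_n'f\|^2+\langle R_nG_n'f,G_n'f\rangle\big)\\&\le202\varepsilon+24\langle Rf,f\rangle .\end{aligned}$$
Thus $(z_j,\sqrt{24}\,\hat v_j,2\hat a_j)$ is a $(202\varepsilon,192C)$-system. ∎

We next compare the functions $\Theta_S^*$ with one another.

**4.2. Definition.** *For sequences $S=(z_j)$ and $S'=(w_i)$, write $S\preceq S'$ if there are numbers $t_{ij}\ge0$ and a constant $C$ such that*

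*a) $\sum_jt_{ij}\le C$ for every $i$;*

*b) $\sum_it_{ij}d_{w_i}|f(w_i)|^2\le C\|f\|_2^2$ for every $j$ and every scalar $f\in H^2$;*

*c) $\sum_it_{ij}(1-|\beta_{z_j}(w_i)|^2)\ge1$ for every $j$.*

*An ideal of sequences is a nonempty family which is closed under concatenation and contains $S$ whenever it contains some $S'$ with $S\preceq S'$.*

Condition b) says that the measures $\sum_it_{ij}d_{w_i}\delta_{w_i}$ are Carleson measures, uniformly in $j$.

**4.3. Lemma.** *Let $y\in L^\infty(\ell^2(S),E)$ and $\gamma>0$. There is a row $a\in H^\infty(\ell^2(S),E)$ such that $\|T_y(k_{z_j}e_j)-a_jk_{z_j}\|_2\le\gamma$ for all $j$.*

**Proof.** Write $f_j=T_y(k_{z_j}e_j)$, $\kappa_j=\kappa_{z_j}$ and $\varphi_j=\varphi_{z_j,s}$. The function $f_j/k_{z_j}$ is the analytic projection of $ye_j$ in $L^2(m_{z_j})$. After a Möbius change of variable, Theorem 2.2 ii) bounds its $L^4(m_{z_j})$-norm by $C\|y\|_\infty$. By (1) we can therefore fix $s$ so that $\|(1-\varphi_j^2)f_j\|_2\le\gamma/2$ for all $j$.

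Put $\psi_j=\varphi_j/(\kappa_j+s)$ and $a_j^0=d_{z_j}^{1/2}\psi_jf_j$. Then $|\psi_j|\le1/s$ and $a_j^0k_{z_j}=\varphi_j^2f_j$. For finitely supported $\rho\ge0$, the row $(\rho_j^{1/4}a_j^0)$ equals
$$P_+\big(y\operatorname{diag}(\rho_j^{1/4}\kappa_j)\big)\operatorname{diag}(\psi_j).$$
The fourth power of its $\|\cdot\|_4$-norm is the left side of (2). Since $\|\kappa_j\|_4^4\le4d_{z_j}$, Theorem 2.2 ii) shows that (2) holds. Apply Lemma 2.6 iii) with $\gamma/2$. ∎

**4.4. Proposition.** *i) If $S\preceq S'$ and $S'\in Z(B)$, then $S\in Z(B)$.*

*ii) Let $x$ be a finite sum of products of bounded analytic functions and copies of $\Theta_{S'}^*$. If $\|\Theta_S^*-x\|_\infty\le1/2$, then $S\preceq S'$.*

**Proof.** i) Put $x_i=\sum_j\pm t_{ij}^{1/2}e_j\in\ell^2(S)$, with independent random signs. Conditions a) and b) say that $|x_i|^2\le C$ and $\sum_i\mathbb E[k_{w_i}x_i]\le C$. Apply Theorem 2.2 iv) to finite sets of indices $i$ and $j$, and use compactness of the space of signs. We get signs for which $\sum_i[k_{w_i}x_i]\le4C$.

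By Lemma 2.3 i), this sum is $H_y^*H_y$ for some $y=\Theta_{S'}^*u\in B(\ell^2(S),\ell^2(S'))$. By c),
$$\|H_y(k_{z_j}e_j)\|^2=\sum_it_{ij}|\langle k_{z_j},k_{w_i}\rangle|^2\ge1 .$$
Now use Lemma 2.4.

ii) Repeated use of
$$\|H_{x_1x_2}f\|\le\|H_{x_1}T_{x_2}f\|+\|x_1\|_\infty\|H_{x_2}f\|$$
gives bounded functions $y_1,\dots,y_r$ with $\|H_xf\|\le\sum_l\|H_{\Theta_{S'}^*}T_{y_l}f\|$ for all $f$. Take $f=k_{z_j}e_j$, for which $\|H_xf\|\ge1/2$. Lemma 4.3 provides $a^{(l)}\in H^\infty(\ell^2(S),\ell^2(S'))$ such that, for all $j$,
$$\frac1{16r}\le\sum_l\|H_{\Theta_{S'}^*}(a_j^{(l)}k_{z_j})\|^2=\sum_{l,i}|a_{ij}^{(l)}(w_i)|^2\,(1-|\beta_{z_j}(w_i)|^2).$$
Put $t_{ij}=16r\sum_l|a_{ij}^{(l)}(w_i)|^2$. Then c) holds. Condition a) holds because the rows of $a^{(l)}(w_i)$ are uniformly bounded. Condition b) follows from
$$\sum_id_{w_i}|a_{ij}^{(l)}(w_i)f(w_i)|^2\le\sum_i\|a_{ij}^{(l)}f\|_2^2\le\|a^{(l)}\|_\infty^2\|f\|_2^2 .\qquad∎$$

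We come to the main result.

**4.5. Theorem.** *Let $\mathcal H$ be a separable Hilbert space, $A=H^\infty(B(\mathcal H))$ and $X=L^\infty(B(\mathcal H))$.*

*i) Every norm closed algebra $B$ with $A\subset B\subset X$ is the closure of the set of finite sums*
$$a_0+a_1\theta_1^*+\dots+a_r\theta_r^*,$$
*where $a_l\in A$ and the $\theta_l\in A$ are interpolating inner functions with $\theta_l^*\in B$.*

*ii) $B$ is also the closure of the set of functions $a_0+c\,\Theta_S^*u$, where $S\in Z(B)$ and $a_0,c,u$ are bounded and analytic.*

*iii) If $\dim\mathcal H=\infty$, then $B\mapsto Z(B)$ is an order isomorphism from the intermediate algebras onto the ideals of sequences.*

**Proof.** Let $b\in B$ with $\|b\|_\infty\le1$. Take an $(\varepsilon,C)$-system $(S,(v_j),a)$ for $b$, and put $R=\sum[k_{z_j}v_j]$. The function $ba$ lies in $B(\ell^2(S),\mathcal H)$ and satisfies $\|H_{ba}(k_{z_j}e_j)\|\ge1$. By Lemma 2.4, $S\in Z(B)$. The two parts of Lemma 2.3 now give analytic $c,u$ with $\operatorname{dist}(b-c\,\Theta_S^*u,A)\le\sqrt\varepsilon$. This proves ii).

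For i), omit the indices with $v_j=0$. Apply Lemma 2.5, with error $\varepsilon/C$, to $w_j=k_{z_j}v_j/|v_j|$ and $\mu_j=|v_j|^2/C$. We obtain a bounded sum $\sum n_j[w_j]$ with
$$H_b^*H_b\le\varepsilon+R\le2\varepsilon+C\eta\sum n_j[w_j].$$
By Theorem 2.2 v), the family in which $w_j$ occurs $n_j$ times is a union of finitely many Riesz sequences. None of these repeats a vector, so they are indexed by subsequences $S_1,\dots,S_r$ of $S$. Each $S_l$ belongs to $Z(B)$.

Let $K_l$ be the closed span of the $l$-th Riesz sequence, and $P_l$ the projection onto it. The space $K_l$ is invariant under the backward shift. By the Beurling–Lax–Halmos theorem, $K_l^\perp=\theta_lH^2(E_l)$, with $\theta_l$ analytic and isometric almost everywhere. The backward shift on $K_l$ is similar to a diagonal operator with entries in $\mathbf D$, so the powers of its adjoint tend strongly to zero. Hence, for $f\in H^2(\mathcal H)$,
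$$0=\lim_n\|P_l\zeta^nf\|^2=\|f\|^2-\|\theta_l^*f\|^2 .$$
Thus $\theta_l$ is unitary almost everywhere. We may take $E_l=\mathcal H$, and $\theta_l$ is then an interpolating inner function.

The projection $P_l=H_{\theta_l^*}^*H_{\theta_l^*}$ and the sum $\sum_{S_l}[w_j]$ are each bounded by a multiple of the other. One of these bounds, with Lemma 2.3 and $S_l\in Z(B)$, gives $\theta_l^*\in B$. The other gives
$$H_b^*H_b\le2\varepsilon+C'\sum_lH_{\theta_l^*}^*H_{\theta_l^*}.$$
Apply Lemma 2.3 ii) to the column $y=\sqrt{C'}\,(\theta_l^*)_l$. It yields $a_l\in A$ with $\operatorname{dist}(b-\sum a_l\theta_l^*,A)\le\sqrt{2\varepsilon}$. This proves i).

For iii), $Z(B)$ is an ideal by Proposition 4.4 i). By ii), $B_1\subset B_2$ if and only if $Z(B_1)\subset Z(B_2)$. It remains to prove surjectivity.

Given an ideal $\mathcal I$, let $B$ be the closed algebra generated by $A$ and all $c\,\Theta_{S'}^*u\in X$ with $S'\in\mathcal I$ and $c,u$ bounded and analytic. Since $\ell^2(S')$ embeds isometrically in $\mathcal H$, we have $\mathcal I\subset Z(B)$. Conversely, let $S\in Z(B)$. Then $\Theta_S^*$ is within $1/2$ of a finite sum of products of analytic functions and finitely many $\Theta_{S'}^*$ with $S'\in\mathcal I$. By concatenation we may use a single $S'\in\mathcal I$. Proposition 4.4 ii) gives $S\preceq S'$, so $S\in\mathcal I$. ∎

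We finish with the consequences for maximality in the norm topology.

**4.6. Corollary.** *i) Every intermediate algebra other than $A$ contains all continuous functions from $\mathbf T$ to the compact operators on $\mathcal H$.*

*ii) Let $\dim\mathcal H=\infty$. Then $X$ is generated, as a norm closed algebra, by $A$ and the adjoint of one inner function. Every proper intermediate algebra is contained in a maximal proper norm closed subalgebra of $X$.*

**Proof.** i) By Theorem 4.5 ii), $Z(B)$ contains a nonempty sequence $S'$. The one-term sequence $(0)$ satisfies $(0)\preceq S'$. Hence $B$ contains $\bar\zeta e$ for every rank one operator $e$. Taking products and closed linear spans gives the assertion.

ii) Let $S'=(w_i)$ be dense in $\mathbf D$. Given any $S=(z_j)$, choose distinct indices $i(j)$ with $|\beta_{z_j}(w_{i(j)})|\le1/2$. Put $t_{i(j),j}=2$, and $t_{ij}=0$ otherwise. This shows that $S\preceq S'$.

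Identify $\ell^2(S')$ with $\mathcal H$. By Theorem 4.5, an intermediate algebra equals $X$ exactly when it contains $\Theta_{S'}^*$. The union of a chain of ideals omitting $S'$ is again an ideal omitting $S'$, so Zorn's lemma gives the last assertion. ∎

Part i) contains the $w^*$-maximality of $A$, which is a case of [22] and [17]. The last assertion of ii) fails for $\mathcal H=\mathbb C$ by [9].
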